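\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\newcommand{\qf}[2]{\langle #1|#2|#1\rangle}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Performance Bounds on Quantum Compressed Sensing with Single-Qubit Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that every pure quantum state with a short description can be learned from few copies by measuring one qubit at a time. For any list of $M$ pure states on $N$ qubits, $O(N\log M/\delta)$ copies suffice to learn an unknown member to expected infidelity $\delta$. Earlier general guarantees for single-qubit measurements grow linearly with $M$ or with $2^N$. The bound is within a factor $O(N)$ of the worst-case optimum for arbitrary entangled measurements. It follows from an oracle inequality that holds for every penalty obeying the Kraft inequality and for every true state, pure or mixed. In particular, polynomially many single-qubit measurements suffice for all outputs of polynomial-size circuits and for all matrix product states of polynomial bond dimension. The measurements are adaptive within each copy and between copies, and we show that giving up either form of adaptivity can cost exponentially many copies.
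\end{abstract}

\section{Introduction}
\label{sec:intro}

A pure state of $N$ qubits has $d=2^N$ amplitudes, but the states prepared in experiments usually have much shorter descriptions. When arbitrary measurements are allowed, the length of the description governs the cost of learning the state. A member of a list of $M$ candidates can be learned to constant accuracy from $O(\log M)$ copies \cite{HKP}, and the output of a circuit with $G$ gates can be learned to infidelity $\delta$ from $\widetilde O(G/\delta)$ copies \cite{Zhao}. These procedures apply an entangling circuit to the state before reading it out. The circuit can be made shallow \cite{SHH}, but it still uses the kind of gate that tomography is often meant to test.

It is therefore natural to measure the qubits individually. The observation model is then
\begin{equation}
p(y\,|\,\rho,B)=\qf{y}{\rho},\qquad y\in B,
\label{eq:model}
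\end{equation}
where $\rho$ is the unknown state and $B$ is an orthonormal basis that can be measured one qubit at a time. Under this constraint, does a short description still guarantee a small number of copies, however entangled the state may be?

To our knowledge, this has been answered only under further assumptions. Positive results cover matrix product states determined by their local marginals \cite{Cramer}, sparse states \cite{LJS}, and candidates whose associated Markov chains mix rapidly \cite{HPS}. Goldar et al.\ \cite{Goldar} exhibit a family that is easy for adaptive Pauli measurements and exponentially hard for nonadaptive ones. For an arbitrary list, two routes are available. One can ignore the list and use the algorithm of Grewal et al.\ \cite{Grewal}, at a cost of $\widetilde O(2^N/\delta)$ copies. One can also test the candidates in turn with the adaptive certification procedure of Gupta, He and O'Donnell \cite{GHO}, which works for every pure target, at a cost of $\widetilde O(MN/\delta)$ copies. Both costs are exponential for circuits of polynomial size. The difficulty is that a certification measurement is tailored to one target, while learning from $\log M$ copies requires each measurement to be informative about many candidates at once.

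In this paper we answer the question affirmatively. We follow the approach that Willett and Raginsky \cite{WR} developed for compressed sensing under the physical constraints of photon counting. They control the Hellinger error of the observed distribution by a likelihood with a Kraft penalty, as in Li and Barron \cite{LB}, keep the candidate intensities bounded away from zero, and use a near-isometry of a physically realizable sensing matrix to pass from Hellinger error to signal error. Carrying this program over to (\ref{eq:model}), we prove
\[
\E R(\rho,\widehat\psi)\le 1200N\inf_{\phi\in\Gamma}
\Big[R(\rho,\phi)+\frac{\pen(\phi)}{n}\Big],
\]
where $R$ is the infidelity, $n$ is the number of copies, and $\Gamma$ is any countable set of pure states.

In our setting no design fixed in advance is a near-isometry. The main new step is to construct, for any probability distribution on the candidates, a single-qubit measurement that is a near-isometry \emph{on average over that distribution}. The closest earlier work is \cite{GHO}. From it we take the use of bases that are unbiased for two states, and the argument that leaves one qubit unmeasured and sums over its position. We add two ingredients. The first is to balance a third, mixed state, which represents all the competing candidates together. The second is a stopping rule that handles distributions with no dominant direction.

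\section{Problem formulation}
\label{sec:problem}

We receive $n$ copies of an unknown density matrix $\rho$ on $N$ qubits. A unit vector $\psi$ is identified with the state $\psi\psi^\dagger$, and logarithms are natural unless a base is shown. The \emph{risk} of a pure estimate $\psi$ is
\[
R(\rho,\psi)\triangleq 1-\qf{\psi}{\rho}
=\|(I-\psi\psi^\dagger)\rho^{1/2}\|_F^2 .
\]
Splitting $\rho^{1/2}$ into $\phi\phi^\dagger\rho^{1/2}$ and $(I-\phi\phi^\dagger)\rho^{1/2}$ gives, for every unit vector $\phi$,
\begin{equation}
R(\rho,\psi)\le 2R(\rho,\phi)+2R(\phi,\psi).
\label{eq:triangle}
\end{equation}

Each copy is measured in a \emph{tree basis}. This means that we select a qubit, measure it in an orthonormal basis of $\C^2$, and repeat until every qubit has been measured once. Each choice of qubit and basis may depend on the outcomes already obtained. The $d$ possible records correspond to an orthonormal basis $B$ of product vectors, and the outcome follows (\ref{eq:model}). No ancillas, entangling gates or joint measurements of copies are used.

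For vectors $u,v$, not necessarily normalized, define
\[
H_B^2(u,v)\triangleq\sum_{y\in B}\big(|\ip{y}{u}|-|\ip{y}{v}|\big)^2 .
\]
For unit vectors, this is the squared Hellinger distance between the two outcome distributions.

Let $\Gamma$ be a nonempty countable set of unit vectors with a finite penalty satisfying the Kraft inequality
\begin{equation}
\sum_{\psi\in\Gamma}e^{-\pen(\psi)}\le 1 .
\label{eq:kraft}
\end{equation}
Section~\ref{sec:sensing} associates with every distribution $\pi$ on $\Gamma$ a list $\mathcal B(\pi)$ of $3N$ tree bases. The estimator starts from $\pi_1(\psi)\propto e^{-\pen(\psi)}$ and does the following for $t=1,\ldots,n$.
\begin{enumerate}
\item Draw $B_t$ uniformly from $\mathcal B(\pi_t)$, and measure copy $t$ in this basis to obtain $y_t$.
\item With $m_t(y)\triangleq\sum_\psi\pi_t(\psi)|\ip{y}{\psi}|$, set
\begin{equation}
\pi_{t+1}(\psi)=\pi_t(\psi)\,
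\frac{|\ip{y_t}{\psi}|+m_t(y_t)}{2m_t(y_t)} .
\label{eq:update}
\end{equation}
If $m_t(y_t)=0$, set $\pi_{t+1}=\pi_t$.
\end{enumerate}
Finally, it draws $T$ uniformly from $\{1,\ldots,n\}$ and returns $\widehat\psi\sim\pi_T$.

Each $\pi_t$ is a probability distribution with full support. The update multiplies the weights by the square root of the likelihood, shifted by an offset common to all candidates. Because of the offset, one observation can reduce a weight by at most a factor of two.

\section{Properties of the sensing bases}
\label{sec:sensing}

The following theorem takes the place of the restricted isometry property. It is the only fact about the design that the oracle inequality uses.

\begin{thm}\label{thm:sensing}
Let $\pi$ be a distribution on pure states of $N$ qubits. There is a list $\mathcal B(\pi)$ of $3N$ tree bases, depending only on $\bar\rho=\E_{\psi\sim\pi}\psi\psi^\dagger$, such that for every unit vector $\phi$,
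\[
\E_{B}\,\E_{\psi\sim\pi}H_B^2(\psi,\phi)\ge
\frac{1}{72N}\,\E_{\psi\sim\pi}R(\phi,\psi),
\]
where $B$ is uniform on $\mathcal B(\pi)$.
\end{thm}

The bases postpone the measurement of one qubit, and measure the others so as to leave that qubit in a mixed conditional state under $\bar\rho$. Every individual candidate leaves it in a pure state. The candidates must therefore disagree about this qubit, and a random Pauli measurement detects the disagreement. We need three lemmas.

\begin{lem}\label{lem:balance}
(a) Given two states and a designated qubit, there is a basis of that qubit whose outcomes have probability $1/2$ under both states.

(b) Given three states on the same qubits, there is a tree basis in which all three have the same outcome distribution.
\end{lem}

\begin{IEEEproof}
Measuring a qubit with Bloch vector $v\in\mathbb R^3$ along a unit axis $\nu$ gives probabilities $(1\pm\nu\cdot v)/2$. For (a), take $\nu$ orthogonal to both Bloch vectors. For (b), let $v_1,v_2,v_3$ be the Bloch vectors of the first qubit, and take $\nu$ orthogonal to $v_1-v_3$ and $v_2-v_3$. Each outcome then has the same probability under the three states. If this probability is positive, continue by induction with the three conditional states. Otherwise, complete the basis arbitrarily.
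\end{IEEEproof}

For $u,v\in\C^2$, let $h^2(u,v)$ be the average of $H_B^2(u,v)$ over the three Pauli bases. For a unit vector $c\in\C^2$, let $c^\perp$ denote a unit vector orthogonal to it.

\begin{lem}\label{lem:qubit}
Let $u$ be a random vector in $\C^2$ with
\[
\E uu^\dagger=P\big(\lambda cc^\dagger+(1-\lambda)\tau\big),
\]
where $P\ge0$, $\lambda\in[0,1]$, $c$ is a unit vector and $\tau$ is a state. Then, for every $v\in\C^2$,
\[
\E h^2(u,v)\ge\frac{\lambda}{12}
\max\big\{(1-\lambda)P\qf{c^\perp}{\tau},\,|\ip{c^\perp}{v}|^2\big\}.
\]
\end{lem}

\begin{IEEEproof}
Put $S=\|u\|^2+\|v\|^2$ and $\Delta=uu^\dagger-vv^\dagger$, and suppose $S>0$. Each of the six Pauli eigenvectors $e$ satisfies
\[
\big(|\ip{e}{u}|-|\ip{e}{v}|\big)^2\ge \qf{e}{\Delta}^2/(2S).
\]
Expanding $\Delta$ in Pauli matrices shows that
\begin{align*}
\sum_e\qf{e}{\Delta}^2&=\Tr\Delta^2+(\Tr\Delta)^2\\
&\ge S^2/2-2|\ip{u}{v}|^2\\
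&\ge (S/2)\big(S-2|\ip{u}{v}|\big).
\end{align*}
Hence $12h^2(u,v)\ge S-2|\ip{u}{v}|$, which also holds when $S=0$.

Write $v=\|v\|\hat v$ with $\hat v$ a unit vector. Let $\sigma=\lambda cc^\dagger+(1-\lambda)\tau$ and $\kappa=\qf{\hat v^\perp}{\sigma}$. Since $\E|\ip{u}{v}|^2=P\|v\|^2(1-\kappa)$, Jensen's inequality gives
\begin{align*}
12\,\E h^2(u,v)&\ge P+\|v\|^2-2\|v\|\sqrt{P(1-\kappa)}\\
&\ge\kappa\max\{P,\|v\|^2\},
\end{align*}
where the last step completes the square in either $\|v\|$ or $\sqrt P$.

It remains to bound $\kappa$ in two ways. First, $\kappa\ge\lambda|\ip{\hat v^\perp}{c}|^2=\lambda|\ip{c^\perp}{\hat v}|^2$. Second, $\kappa$ is at least the smaller eigenvalue of $\sigma$, and so
\begin{align*}
\kappa\ge\det\sigma
&=\lambda(1-\lambda)\qf{c^\perp}{\tau}+(1-\lambda)^2\det\tau\\
&\ge\lambda(1-\lambda)\qf{c^\perp}{\tau}.
\end{align*}
Multiplying the first bound by $\|v\|^2$ and the second by $P$ proves the lemma.
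\end{IEEEproof}

\begin{lem}\label{lem:tree}
Let $\psi$ be a random vector on $k\ge1$ qubits, not necessarily normalized, with
\[
\E\psi\psi^\dagger=P\big(\lambda\chi\chi^\dagger+(1-\lambda)\tau\big).
\]
Here $P>0$, $\lambda\in[0,1]$, $\chi$ is a unit vector, and $\tau$ is a state with $\tau\chi=0$. There are tree bases $B_{j,a}$, for $1\le j\le k$ and $1\le a\le3$, depending only on $\chi$ and $\tau$, such that every vector $\phi$ satisfies
\begin{multline*}
\frac13\sum_{j,a}\E H_{B_{j,a}}^2(\psi,\phi)\\
\ge\frac{\lambda}{12}\max\big\{(1-\lambda)P,\ \|\phi\|^2-|\ip{\chi}{\phi}|^2\big\}.
\end{multline*}
\end{lem}

\begin{IEEEproof}
Apply Lemma~\ref{lem:balance}(a) to qubits $1,\ldots,k$ in order, each time with the conditional states of $\chi$ and $\tau$. To each binary string $x$ of length $|x|\le k$, this assigns a unit product vector $e_x$ on the first $|x|$ qubits with
\[
\bra{e_x}\chi=2^{-|x|/2}\chi_x,\qquad
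\qf{e_x}{\tau}=2^{-|x|}\tau_x .
\]
The brackets act only on the first $|x|$ qubits, $\chi_x$ is a unit vector, and $\tau_x$ is a state.

Let $g_x=e_x\otimes\chi_x$. The $g_x$ with $|x|=k$ form an orthonormal basis, $g_\emptyset=\chi$, and $g_x=(g_{x0}+g_{x1})/\sqrt2$. Consequently the Haar wavelets
\[
w_x\triangleq(g_{x0}-g_{x1})/\sqrt2,\qquad |x|<k,
\]
form an orthonormal basis of the orthogonal complement of $\chi$. In particular,
\begin{equation}
\begin{split}
\sum_x\qf{w_x}{\tau}&=1,\\
\sum_x|\ip{w_x}{\phi}|^2&=\|\phi\|^2-|\ip{\chi}{\phi}|^2 .
\end{split}
\label{eq:parseval}
\end{equation}

Fix $j$ and a string $x$ of length $j-1$, and write $e_{xb}=e_x\otimes f_b$ for $b=0,1$. Consider three states on qubits $j+1,\ldots,k$: the pure states $\chi_{x0}$ and $\chi_{x1}$, and the partial trace of $\tau_x$ over qubit $j$. By Lemma~\ref{lem:balance}(b), there is a tree basis $Y_x$ in which they have a common outcome distribution $q_x$. (If $j=k$, take $Y_x=\{1\}$.)

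The basis $B_{j,a}$ is defined as follows. Measure the first $j-1$ qubits in the basis $\{e_x\}$. On outcome $x$, measure the last $k-j$ qubits in $Y_x$. Then measure qubit $j$ in the $a$th Pauli basis.

For $y\in Y_x$, write $\ip{y}{\chi_{xb}}=\sqrt{q_x(y)}\,\omega_b(y)$ with $|\omega_b(y)|=1$, and set
\begin{align*}
c_{xy}&=\big(\omega_0(y)f_0+\omega_1(y)f_1\big)/\sqrt2,\\
c_{xy}^\perp&=\big(\omega_0(y)f_0-\omega_1(y)f_1\big)/\sqrt2,\\
z_{xy}&=e_x\otimes c_{xy}^\perp\otimes y .
\end{align*}
Then $w_x=\sum_y\sqrt{q_x(y)}\,z_{xy}$. The Cauchy--Schwarz inequality, applied to $\phi$ and to each eigenvector of $\tau$, gives
\begin{equation}
\begin{split}
\sum_y|\ip{z_{xy}}{\phi}|^2&\ge|\ip{w_x}{\phi}|^2,\\
\sum_y\qf{z_{xy}}{\tau}&\ge\qf{w_x}{\tau}.
\end{split}
\label{eq:cs}
\end{equation}

Let $K_{xy}=\bra{e_x}\otimes I\otimes\bra{y}$, which maps onto qubit $j$, and put $p_{xy}=2^{1-j}q_x(y)$. By the choice of $Y_x$,
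\[
K_{xy}\chi=\sqrt{p_{xy}}\,c_{xy},\qquad
\Tr\big(K_{xy}\tau K_{xy}^\dagger\big)=p_{xy}.
\]
The second identity is the reason for balancing the third state. It lets us write $K_{xy}\tau K_{xy}^\dagger=p_{xy}\tau_{xy}$ for a state $\tau_{xy}$. The vector $u=K_{xy}\psi$ therefore satisfies
\[
\E uu^\dagger=Pp_{xy}\big(\lambda c_{xy}c_{xy}^\dagger+(1-\lambda)\tau_{xy}\big),
\]
with the same $\lambda$ on every branch. Lemma~\ref{lem:qubit} yields
\begin{multline}
\E h^2(K_{xy}\psi,K_{xy}\phi)\\
\ge\frac{\lambda}{12}\max\big\{(1-\lambda)P\qf{z_{xy}}{\tau},\ |\ip{z_{xy}}{\phi}|^2\big\}.
\label{eq:branch}
\end{multline}
By the definition of $B_{j,a}$,
\[
\frac13\sum_aH^2_{B_{j,a}}(\psi,\phi)
=\sum_{|x|=j-1}\sum_{y\in Y_x}h^2(K_{xy}\psi,K_{xy}\phi).
\]
Summing (\ref{eq:branch}) over $j,x,y$, and then using (\ref{eq:cs}) and (\ref{eq:parseval}), proves each of the two lower bounds in the lemma.
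\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:sensing}]
Let $\lambda$ be the largest eigenvalue of $\bar\rho$. We consider two cases.

1) $\lambda\ge1/3$. Let $\chi$ be a top eigenvector and write $\bar\rho=\lambda\chi\chi^\dagger+(1-\lambda)\tau$ with $\tau\chi=0$. If $\lambda=1$, any such state $\tau$ will do. Take the bases of Lemma~\ref{lem:tree} with $k=N$ and $P=1$. With $F=|\ip{\chi}{\phi}|^2$,
\[
\E_B\E_\psi H_B^2(\psi,\phi)
\ge\frac{\max\{1-\lambda,1-F\}}{36N}
\ge\frac{1-\lambda F}{72N}.
\]
This suffices, because $\E_\psi R(\phi,\psi)=1-\qf{\phi}{\bar\rho}\le1-\lambda F$.

2) $\lambda<1/3$. Measure qubits $1,2,\ldots$ in order, each in a basis whose outcomes have probability $1/2$ under the current conditional state of $\bar\rho$. Stop as soon as that conditional state has an eigenvalue of at least $1/3$. This happens with at least one qubit left, since every one-qubit state has an eigenvalue of at least $1/2$.

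Each step replaces a state $\sigma$ by $2\qf{f}{\sigma}$ for a unit vector $f\in\C^2$. It therefore at most doubles the largest eigenvalue. At every stopping node $s$, the largest eigenvalue $\lambda_s$ thus lies in $[1/3,2/3)$, and
\[
\lambda_s(1-\lambda_s)\ge2/9 .
\]

Let $e_s$ be the product vector observed at $s$, let $P_s$ be its probability under $\bar\rho$, and let $k_s$ be the number of qubits left. Apply Lemma~\ref{lem:tree} to the random vector $\bra{e_s}\psi$, with parameters $P_s$ and $\lambda_s$. The $(j,a)$th basis of $\mathcal B(\pi)$ continues from $s$ with the basis $B_{j,a}$ of the lemma if $j\le k_s$, and with an arbitrary tree basis otherwise. Since $H_B^2$ is additive over the stopping nodes and $\sum_sP_s=1$,
\[
\E_B\E_\psi H_B^2(\psi,\phi)
\ge\sum_s\frac{P_s\lambda_s(1-\lambda_s)}{12N}\ge\frac1{54N}.
\]
As $R\le1$, the theorem follows.
\end{IEEEproof}

\section{An oracle inequality for the expected infidelity}
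\label{sec:oracle}

We can now compare the estimator with the best penalized candidate that could be chosen if $\rho$ were known.

\begin{thm}\label{thm:main}
Suppose that $\pen$ satisfies (\ref{eq:kraft}). For every state $\rho$ on $N$ qubits and every $n\ge1$, the estimator of Section~\ref{sec:problem} satisfies
\begin{equation}
\E R(\rho,\widehat\psi)\le1200N\inf_{\phi\in\Gamma}
\Big[R(\rho,\phi)+\frac{\pen(\phi)}{n}\Big].
\label{eq:main}
\end{equation}
\end{thm}

\noindent{\bf Remark 1.} If $|\Gamma|=M$ and $\rho\in\Gamma$, the choice $\pen\equiv\log M$ gives expected infidelity at most $1200N\log M/n$. No separation between the candidates is needed. The theorem also covers an imperfect, mixed preparation: infidelity $\eta$ with some candidate adds at most $1200N\eta$ to the bound.

\smallskip
\noindent{\bf Remark 2.} The update (\ref{eq:update}) is a square-root version of the Soft-Bayes rule \cite{SoftBayes}, and the bounded ratio $\xi$ in the proof is the one used in $\rho$-estimation \cite{BB}. Choosing each experiment so that its information controls the current loss is a principle from sequential decision theory \cite{RVR,DEC}. Theorem~\ref{thm:sensing} shows that such an experiment always exists among single-qubit measurements.

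\smallskip
\begin{IEEEproof}
We begin with a scalar inequality. Let $a,b\ge0$ and $m>0$. Put $\xi=(a-m)/(a+m)\in[-1,1]$ and $e=b-(a+m)/2$. Since $\log z\ge1-1/z$,
\begin{align}
b^2\log\frac{a+m}{2m}&\ge b^2\xi\nonumber\\
&=\frac{a^2-m^2}{4}+e(a-m)+e^2\xi\nonumber\\
&\ge\frac{a^2-m^2}{4}+e(a-m)-e^2\nonumber\\
&=\frac{a(a-m)}{2}-(b-a)^2 .
\label{eq:scalar}
\end{align}

Fix $\phi\in\Gamma$, and condition on the first $t-1$ rounds and on $B_t$. For $y\in B_t$, let
\[
a(y)=|\ip{y}{\phi}|,\qquad b(y)=\|\rho^{1/2}y\| .
\]
The outcome $y$ has probability $b(y)^2$. Apply (\ref{eq:scalar}) with $m=m_t(y)$. If $m_t(y)=0$, then $a(y)=0$ and the weights do not change, so the bound remains valid with left side zero. Summing over $y$ gives
\begin{multline}
\E_{y_t}\log\frac{\pi_{t+1}(\phi)}{\pi_t(\phi)}
\ge\frac12\Big(1-\sum_ya(y)m_t(y)\Big)\\
-\sum_y\big(b(y)-a(y)\big)^2 .
\label{eq:step}
\end{multline}
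The first term on the right equals $\frac14\E_{\psi\sim\pi_t}H_{B_t}^2(\psi,\phi)$. For the second, the triangle inequality gives
\begin{align*}
\sum_ya(y)b(y)&\ge\Big\|\sum_y\ip{y}{\phi}\rho^{1/2}y\Big\|\\
&=\|\rho^{1/2}\phi\|\ge1-R(\rho,\phi),
\end{align*}
so that $\sum_y(b(y)-a(y))^2\le2R(\rho,\phi)$.

Now average (\ref{eq:step}) over $B_t$, apply Theorem~\ref{thm:sensing}, and average over the earlier rounds:
\[
\E\log\frac{\pi_{t+1}(\phi)}{\pi_t(\phi)}
\ge\frac{\E\,\E_{\psi\sim\pi_t}R(\phi,\psi)}{288N}-2R(\rho,\phi).
\]
The left sides telescope. Their sum over $t\le n$ is at most $\pen(\phi)$, because $\pi_{n+1}(\phi)\le1$ and (\ref{eq:kraft}) implies $\pi_1(\phi)\ge e^{-\pen(\phi)}$. By the definition of $\widehat\psi$,
\[
\E R(\phi,\widehat\psi)\le288N\Big[2R(\rho,\phi)+\frac{\pen(\phi)}n\Big].
\]
Combining this with (\ref{eq:triangle}), we obtain
\[
\E R(\rho,\widehat\psi)\le(1152N+2)R(\rho,\phi)+576N\,\frac{\pen(\phi)}n .
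\]
Since $\phi$ was arbitrary, (\ref{eq:main}) follows.
\end{IEEEproof}

\section{Risk bounds for compressible states}
\label{sec:rates}

To apply Theorem~\ref{thm:main} to continuous families, we quantize them. Let $\mathcal C_1,\mathcal C_2,\ldots$ be sets of pure states, and let $\Gamma_k\subseteq\mathcal C_k$ be a finite net of Euclidean radius $n^{-1/2}$. Take $\Gamma=\bigcup_k\Gamma_k$, and give the members of $\Gamma_k$ the penalty
\[
L_k=\log|\Gamma_k|+2\log(k+1),
\]
using the smallest value if a state occurs in several nets. This penalty satisfies (\ref{eq:kraft}). Unit vectors obey $R(\psi,\phi)\le\|\psi-\phi\|^2$, so (\ref{eq:triangle}) and (\ref{eq:main}) give
\begin{equation}
\E R(\rho,\widehat\psi)\le1200N\inf_{k}\inf_{\psi\in\mathcal C_k}
\Big[2R(\rho,\psi)+\frac{L_k+2}{n}\Big].
\label{eq:nets}
\end{equation}
The estimator does not need to know the best index $k$. We give four examples, taking $N\ge2$ and $\delta\le1/2$.

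\smallskip
\noindent 1) \emph{Circuits.} Let $\mathcal C_G$ consist of the states prepared from $\ket{0}^{\otimes N}$ by $G$ two-qubit gates, with arbitrary depth and connectivity. Encode the position of each gate, and quantize the gate to operator-norm accuracy $1/(G\sqrt n)$. The errors add along the circuit, so $L_G=O(G\log(NGn))$. Every $\rho\in\mathcal C_G$ is therefore learned to expected infidelity $\delta$ from
\[
n=O\Big(\frac{NG}{\delta}\log\frac{NG}{\delta}\Big)
\]
copies. Up to logarithms, this is $N$ times the bound obtained with entangling measurements in \cite{Zhao}.

\smallskip
\noindent 2) \emph{Matrix product states.} Let $\mathcal C_D$ consist of the open-boundary matrix product states of bond dimension at most $D$. Successive Schmidt decompositions express such a state as a composition of $N$ isometries, each of size at most $2D\times D$. Encode the bond dimensions, and replace each isometry by one from an operator-norm net of radius $1/(N\sqrt n)$. The errors again add, so $L_D=O(ND^2\log(Nn))$, and
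\[
n=O\Big(\frac{N^2D^2}{\delta}\log\frac{ND}{\delta}\Big)
\]
copies suffice. No injectivity, spectral gap or decay of correlations is assumed.

\smallskip
\noindent 3) \emph{Stabilizer states.} There are $2^{O(N^2)}$ stabilizer states, and distinct ones have infidelity at least $1/2$. By Remark~1 and Markov's inequality, $O(N^3)$ copies identify any of them exactly with probability at least $2/3$.

\smallskip
\noindent 4) \emph{States compressible in a basis.} Fix any orthonormal basis of $\C^d$, however entangled, and let $\mathcal C_s$ consist of the unit vectors with at most $s$ nonzero coefficients. Encoding the support and the quantized coefficients gives $L_s=O(s\log(dn))$. An $s$-sparse state is thus learned with risk $O(Ns\log(dn)/n)$.

More generally, suppose that $\rho$ is pure and that its ordered coefficients satisfy $|\theta_{(j)}|\le Kj^{-1/q}$ for some $0<q<2$. Its normalized $s$-term approximation has infidelity $O(s^{-2\beta})$, where $\beta=1/q-1/2$. Taking $s=\min\{d,\lceil(n/\log(dn))^{1/(2\beta+1)}\rceil\}$ in (\ref{eq:nets}) gives, for $n\ge\log(dn)$,
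\[
\E R(\rho,\widehat\psi)=O(N)\Big(\frac{\log(dn)}{n}\Big)^{\frac{2\beta}{2\beta+1}},
\]
with a constant depending only on $K$ and $q$.

\section{Lower bounds on the risk}
\label{sec:lower}

The next theorem shows that the dependence on $M$ and $n$ in Remark~1 is optimal, and that both forms of adaptivity are needed. Part (a) is a standard Assouad argument. An exponential gap as in (b) was shown for Pauli bases in \cite{Goldar}. Part (c) adapts the superposition construction behind the certification lower bound of \cite{GHO}.

\begin{thm}\label{thm:lower}
(a) For $1\le D<d$, there is a list of $M=2^D$ pure states on which every procedure, even one that measures all $n$ copies jointly, has worst-case expected risk at least $\min\{1/16,\,D/(128n)\}$.

(b) There is a list of at most $2\cdot3^N$ pure states for which worst-case expected risk at most $1/4$ requires $n\ge\frac12(3/2)^{N/2}$ if the $n$ tree bases are chosen in advance, possibly at random.

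(c) For all large $N$, there are two pure states for which worst-case expected risk at most $1/4$ requires $n\ge2^{\Omega(N)}$ if each copy is measured in a tensor product of one-qubit bases. This holds even if the bases depend on the outcomes of earlier copies.
\end{thm}

\begin{IEEEproof}
(a) Let $\alpha=\min\{1/2,D/(16n)\}$. For $\theta\in\{\pm1\}^D$, put
\[
\psi_\theta=\sqrt{1-\alpha}\,\ket0+\sqrt{\alpha/D}\,\sum_{j=1}^D\theta_j\ket j .
\]
Sign vectors at Hamming distance $\ell$ give overlap $1-2\alpha\ell/D$, and hence infidelity at least $2\alpha\ell/D$. For $\ell=1$, the $n$-copy states are within trace distance $\sqrt{4n\alpha/D}\le1/2$. Under the uniform prior, any estimate of a coordinate of $\theta$ is therefore wrong with probability at least $1/4$. Let $\widehat\theta$ minimize $R(\psi_{\theta'},\widehat\psi)$ over $\theta'$. By (\ref{eq:triangle}),
\[
4\,\E R(\psi_\theta,\widehat\psi)\ge\E R(\psi_\theta,\psi_{\widehat\theta})\ge\alpha/2 ,
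\]
which proves (a).

For (b) and (c), note that orthogonal states $\psi_\pm$ satisfy $R(\psi_+,\psi)+R(\psi_-,\psi)\ge1$ for every $\psi$. Expected risk at most $1/4$ under both therefore forces the two laws of the data to be at total variation distance at least $1/2$.

(b) For $f\in\{1,2,3\}^N$, let $u_f$ be the product of the $+1$ eigenvectors of the Pauli matrices indexed by $f$, and let $v_f$ be the product of the $-1$ eigenvectors. The list consists of the states $(u_f\pm v_f)/\sqrt2$. In a tree basis $B$, the two states with the same $f$ have total variation distance at most
\[
\sum_{y\in B}|\ip{y}{u_f}||\ip{y}{v_f}|
=\sum_{y\in B}\prod_{i=1}^N\tfrac12\sqrt{1-\nu_i(y)_{f_i}^2},
\]
where $\nu_i(y)$ is the Bloch vector of the $i$th factor of $y$. By concavity of the square root, the average over $f$ is at most $(2/3)^{N/2}$. For $n$ bases chosen in advance, the average distance is at most $n(2/3)^{N/2}$, and this bound survives averaging over a random choice of bases. Some $f$ has distance at most the average, which proves (b).

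(c) Let $s=2\lfloor e^{cN}\rfloor$, where $c>0$ is a small absolute constant. Draw product vectors $u_1,\ldots,u_s$ whose factors are independent and uniform among the six Pauli eigenvectors. Call a qubit \emph{good} for an ordered sextuple of distinct vectors if their factors there have Bloch vectors $+x,-x,+y,-y,+z,-z$, in that order. Put $\kappa=6^{-6}/2$. If $c$ is small, the Chernoff bound and a union bound over at most $s^6$ sextuples give a realization in which every sextuple has at least $\kappa N$ good qubits. In particular, the $u_i$ are orthonormal. Decreasing $c$, we may also assume $(2/3)^{\kappa N/2}\le s^{-2}$. The two orthogonal states are
\[
\psi_\pm=s^{-1/2}\sum_{i=1}^s(\pm1)^iu_i .
\]

Fix a tensor product basis $B$, and let
\[
A_{ij}=\sum_{y\in B}|\ip{y}{u_i}||\ip{y}{u_j}| .
\]
This affinity is a product of one-qubit factors, each at most one. Consider three disjoint pairs of indices. A good qubit, measured along $\nu$, contributes $\prod_{a=1}^3\sqrt{1-\nu_a^2}\le(2/3)^{3/2}$ to the product of their three affinities. One of the three affinities is therefore at most $s^{-2}$. Hence the graph of pairs with $A_{ij}>s^{-2}$ has no three disjoint edges, and some set of at most four indices meets all its edges.

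Delete these indices from both sums defining $\psi_\pm$. Each vector moves by at most $2/\sqrt s$, so its squared amplitudes in $B$ move by at most $4/\sqrt s$ in $\ell_1$ norm. In the squared amplitudes of the two remaining vectors, the diagonal terms agree, and the cross terms have $\ell_1$ norm at most $1/s$ for each vector. The outcome distributions of $\psi_\pm$ are thus within total variation distance $5/\sqrt s$, uniformly in $B$. Coupling the outcomes copy by copy bounds the distance for $n$ adaptively chosen bases by $5n/\sqrt s$. It follows that $n\ge\sqrt s/10$.
\end{IEEEproof}

\section{Conclusion}
\label{sec:conclude}

We have shown that adaptive single-qubit measurements learn any pure state from a number of copies proportional to its description length times the number of qubits. Since Theorem~\ref{thm:main} asks only for the Kraft inequality, it covers every way of describing pure states, including circuits, tensor networks and sparse expansions. The prior knowledge enters the design of each measurement only through the current mean state.

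Two limitations remain. First, we do not know whether the factor $N$ in (\ref{eq:main}) is necessary. It arises because each basis in Lemma~\ref{lem:tree} is analyzed at only one level of the tree. Second, the result bounds the number of copies and not the classical running time, as the estimator maintains a weight for every candidate and diagonalizes matrices of size up to $2^N$. For general circuits, efficient learning is ruled out under cryptographic assumptions even with unrestricted measurements \cite{Zhao}. For narrower families, such as matrix product states, an efficient version may be possible.

\end{document}
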